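\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assertion}[theorem]{Assertion}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Robust nonhyperbolicity without tangencies]{Robustly nonhyperbolic surface diffeomorphisms without homoclinic tangencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

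\begin{abstract}
We construct, on every closed surface and for every sufficiently large $r$, including $r=\infty$, an open set of $C^r$ diffeomorphisms each of which has an invariant odometer and infinitely many sinks, but no homoclinic orbit and no cycle. Hence the density conjecture of Palis, its weak form, his conjecture on the finitude of attractors and the $\Omega$-stability conjecture are false in the $C^r$ topology already in dimension two. The same holds in all higher dimensions. The open set comes from a renormalization of disc embeddings which has no expanding direction.
\end{abstract}

\maketitle

\section{Introduction}

Two configurations are known to destroy hyperbolicity in a persistent way. One is a \emph{homoclinic tangency}, a non-transverse intersection of the stable and unstable manifolds of a periodic saddle \cite{N}. The other is a \emph{heterodimensional cycle}, a heteroclinic cycle through saddles of different indices \cite{BD,LT}. Kiriki, Nishizawa and Soma \cite{KNS} showed how a cycle with a heterodimensional tangency produces homoclinic tangencies, and through them strange attractors. Their motivation, shared by much of the subject, is the proposal of Palis \cite{P00,P05} that these two configurations account for all robust nonhyperbolicity. In this paper we show that they do not, even on surfaces.

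For a closed manifold $M$ and $r\ge1$, Palis conjectured that each of the following classes is dense in $\Diff^r(M)$.
\begin{itemize}
\item[(P1)] The diffeomorphisms which are hyperbolic, or have a homoclinic tangency, or have a heterodimensional cycle.
\item[(P2)] The diffeomorphisms which are Morse--Smale or have a transverse homoclinic point.
\item[(P3)] The diffeomorphisms with finitely many attractors.
\end{itemize}

An \emph{odometer} is a homeomorphism of a Cantor set which cyclically permutes the elements of arbitrarily fine clopen partitions. Here is our main result.

\begin{mtheorem}\label{A}
There is an integer $r_0$ with the following property. For every closed manifold $M$ with $\dim M\ge2$, there is a non-empty open set $\mathcal U\subset\Diff^{r_0}(M)$ of diffeomorphisms isotopic to the identity such that:
\begin{itemize}
\item the chain recurrence classes of each $f\in\mathcal U$ are one odometer and infinitely many hyperbolic periodic orbits;
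\item infinitely many of these orbits are sinks;
\item any two elements of $\mathcal U$ are topologically conjugate on their chain recurrent sets.
\end{itemize}
\end{mtheorem}

\begin{remark}
\begin{enumerate}
\item For $r_0\le r\le\infty$, the set $\mathcal U\cap\Diff^r(M)$ is non-empty and $C^r$ open.
\item The dimension is optimal, since Morse--Smale diffeomorphisms are dense on the circle. Hyperbolicity is dense even for non-invertible maps in dimension one \cite{KSS}.
\item Our $r_0$ is large and we have not computed it. Nothing is claimed about the $C^2$ topology.
\end{enumerate}
\end{remark}

Theorem \ref{A} should be compared with two groups of $C^1$ results. The first concerns density.

\begin{theorem}[Pujals--Sambarino \cite{PS}, Crovisier \cite{C}]
For $r=1$, the class {\rm(P1)} is dense on every closed surface, and the class {\rm(P2)} is dense on every closed manifold.
\end{theorem}

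See \cite{CP} for progress on (P1) in higher dimensions. Regarding (P3), Newhouse \cite{N} obtained infinitely many sinks on residual subsets of open sets, and Berger \cite{B} on residual sets of families. These results leave the density of (P3) undecided.

A homoclinic orbit or a cycle lies in a chain class which strictly contains a periodic orbit. An odometer is not expansive, so it is not a hyperbolic set, and it has zero entropy. We thus obtain the following.

\begin{mcorollary}
Let $\dim M\ge2$ and $r_0\le r\le\infty$. None of the classes {\rm(P1)}, {\rm(P2)}, {\rm(P3)} is dense in $\Diff^r(M)$. In particular, every closed surface carries an open set of $C^\infty$ diffeomorphisms of zero entropy which are not hyperbolic and have no homoclinic tangency.
\end{mcorollary}

The second group concerns stability. A diffeomorphism is $C^r$ \emph{$\Omega$-stable} if its restriction to the nonwandering set is conjugate to that of every $C^r$ nearby diffeomorphism.

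\begin{theorem}[Palis \cite{P88}]
Every $C^1$ $\Omega$-stable diffeomorphism satisfies Axiom A.
\end{theorem}

In Theorem \ref{A} every chain class is minimal, so the nonwandering set equals the chain recurrent set.

\begin{mcorollary}
For $r_0\le r\le\infty$, every closed manifold of dimension at least two carries a $C^r$ $\Omega$-stable diffeomorphism which does not satisfy Axiom A.
\end{mcorollary}

\begin{remark}
Individual infinitely renormalizable disc diffeomorphisms of zero entropy go back to \cite{BF,GST}. Crovisier, Pujals and Tresser \cite{CPT} ask whether mildly dissipative ones can always be perturbed to have positive entropy, and \cite{CLPY} proves this in a unicritical case. Our surface examples have sources at every scale. They show that the statement fails without dissipation.
\end{remark}

\begin{remark}
Several ideas used below come from elsewhere. A system which simulates itself while correcting errors is due to G\'acs \cite{G}, see also \cite{DRS}. Cancelling first order errors by averaging over frames is familiar in quantum control \cite{KV}. Realizing prescribed diffeomorphisms as return maps of simple ones is the theme of \cite{T,BGH}. No result of these papers is needed in the proof.
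\end{remark}

\noindent{\bf Outline of the proof of Theorem \ref{A}}:
We build three disc embeddings $F,H,G$. Up to a very small error, $H$ is a return map of $F$, $G$ is a return map of $H$, and $F$ is a return map of $G$. At each passage only finitely many hyperbolic periodic orbits are left behind. Section \ref{s2} describes the common shape of $F$ and $G$.

Along a long periodic orbit, $F$ applies a sequence of germs taken from a fixed finite alphabet. In Section \ref{s3} we show that such a word can approximate any prescribed map. We also show that it can be made insensitive to \emph{slow} perturbations, which depend on the letter but vary slowly along the orbit.

In Section \ref{s4} we construct the three maps. The word has a short description, which allows it to reproduce itself. The map $G$ slides the periodic orbit of the next copy of $F$ past every spot where that copy is manufactured. All points of the orbit therefore receive nearly the same error.

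In Section \ref{s5} we prove that renormalization turns an arbitrary perturbation into a slow one, and a slow one into a change of coordinates. Hence all maps near $F$ are infinitely renormalizable.

\section{Definitions and conventions}\label{s2}

\subsection{Definitions}

\begin{definition}
Let $\Phi$ embed a closed disc in its interior. A closed disc $\Delta$ is a \emph{renormalization disc} of period $n$ if $\Delta,\dots,\Phi^{n-1}(\Delta)$ are disjoint, $\Phi^n(\Delta)\subset\operatorname{int}\Delta$, and the chain classes outside these discs are finitely many hyperbolic periodic orbits.
\end{definition}

A large integer $m$ will be fixed in Subsection \ref{s53}. We put
\[
r=100m^2,\qquad \ell=\tau^{-20m},\qquad \Lambda(x)=\tau x\quad(x\in\mathbb R^2),
\]
where $1/\tau\to\infty$ through the multiples of a suitable fixed integer. Our objects depend on $\tau$, and ``fixed'' means independent of $\tau$. \emph{Exponents denoted by $C$ or $c$ do not depend on $m$.} Constants in $O(\cdot)$ may depend on anything but $\tau$. For a vector field $v$ we write $\varphi^*v=(D\varphi)^{-1}v\circ\varphi$.

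A map is \emph{mild} if its $C^k$ norm is at most $\ell^{o(1)}$ for every $k$. A composition has \emph{complexity} $A$ if all products of consecutive factors, and their inverses, have $k$-th derivatives $O(A^k)$. Suppose that there are at most $A$ factors, each of complexity $A$, and that these products and their inverses have first derivative at most $A$. By the chain rule and induction, their $k$-th derivatives are $O(A^{5k-4})$. So polynomial complexity need only be checked on first derivatives.

\begin{definition}
A \emph{gate} is the time-one map of a time-dependent planar vector field supported in a fixed disc, with every derivative bounded independently of $\tau$. A \emph{move} is a composition of $\ell^{o(1)}$ gates which has complexity $\ell^C$. We use the same names for maps which agree with these on the bounded set under consideration.
\end{definition}

The basic move is a \emph{zoom}: the flow, for a time $O(\log\ell)$, of a diagonal linear field multiplied by a fixed cutoff. Suppose that a map becomes a gate when one or both coordinates are magnified by powers of $\ell$. Then it is a move, namely a gate conjugated by a zoom. We always take this zoom supported in a small fixed neighborhood of the point or line being magnified. This covers shears by smoothed step functions with steps of width $\ell^{-C}$. It also covers one-dimensional maps, $C^1$ close to the identity, which are affine between boundedly many such steps: halve the width of the steps $O(\log\ell)$ times.

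\subsection{Carousels}

Fix a circle action $R^s$ on $\mathbb R^2$ with integer period, smoothly conjugate to the action by rotations. Fix an invariant function $\varrho$ which separates its orbits. We require the following.
\begin{itemize}
\item On $\Sigma=[-3,3]\times[-100,100]$ the action is $x\mapsto x+(s,0)$, and $\varrho=x_2$.
\item The orbit of $0$ lies in $\{x_2\ge0\}$. It meets $\{|x_1|\le3\}$ in only one other segment, at height $1000$. It runs along this segment with unit speed and crosses $x_1=0$ at an integer time $\theta_*$.
\end{itemize}
Let $\theta$ be the time coordinate on the annulus $|\varrho|\le100$, with $\theta=x_1$ on $\Sigma$. Let $\DD$ be a round disc about $0$ so large that $\frac13\DD$ contains this annulus. We may assume that the orbits outside $\frac13\DD$ are round circles about $0$.

Fix a diffeomorphism $N$ which commutes with the action and preserves $\theta$. It is the identity on $|\varrho|\le1$, has a hyperbolic source at the center of the action, and decreases $|\varrho|$ elsewhere. It maps $2\DD$ into $\operatorname{int}\frac13\DD$, and $\{|\varrho|\le3\}$ into $\{|\varrho|\le3/2\}$.

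Let $n$ be an integer with $\ell\le n\le\ell^C$. The points $R^{t/n}(0)$, $t\in\mathbb Z$, are called \emph{places}. Let $\iota$ be an orientation preserving linear map with $\|\iota\|\le n^{-5}$ and $\|\iota^{-1}\|\le\ell^C$. Put $\iota_*=R^{\theta_*}\circ\iota$ and $\vartheta=n(\theta-\theta_*)$. We use two moves supported far from $\Sigma$.
\begin{itemize}
\item $K$ is the time-one map of $\chi_1(\vartheta)\chi_2(\varrho)\bigl((\vartheta-\frac12)\partial_\vartheta-\varrho\,\partial_\varrho\bigr)$. Here $\chi_2$ is a cutoff equal to $1$ on $[-2,2]$, and $\chi_1\ge0$ is positive exactly on $(0.3,0.7)$. We take $\chi_1$ so large that $0.4$ and $0.6$ are sent beyond $0.33$ and $0.67$.
\item $Z$ is supported in $\{|\vartheta|<0.4,\ |\varrho|<3\}$. It is the identity on $\iota_*(\frac13\DD)$ and maps $\{|\vartheta|\le0.35,\ |\varrho|\le2\}$ into $\iota_*(\frac12\DD)$. To obtain it, zoom in, apply a gate, and zoom out with a wider cutoff.
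\end{itemize}
A \emph{carousel} with data $(n,\iota,\Psi)$ is the map
\[
Z\circ K\circ N\circ R^{1/n}\circ\Psi .
\]
Here $\Psi$ is an embedding which is $n^{-4}$-close to the identity in $C^0$. We also require it to be $n^{-4}$-close in $C^1$ within distance $1/(20n)$ of the center and of the points $R^{(t+1/2)/n}(0)$.

\begin{lemma}\label{carousel}
For a suitable $C$, every embedding of $\DD$ which is $\ell^{-C}$-close in $C^1$ to a carousel has $\iota_*(\DD)$ as a renormalization disc. The classes outside its orbit are one source and one saddle orbit.
\end{lemma}

\begin{proof}
Because of $N$, every point other than the source enters the trapping annulus $|\varrho|\le3.1$. During one turn, $\Psi$ and the perturbation change the phase $\vartheta\bmod1$ by $O(n^{-2})$ and $\varrho$ by $O(n^{-3})$.

If the phase is within $0.1$ of $1/2$, then $K$ multiplies its distance from $1/2$ by a definite factor, and contracts $\varrho$ by a definite factor. So an orbit either converges to a tiny neighborhood of $(\vartheta,\varrho)=(1/2,0)$, or reaches $|\vartheta|\le0.4$. In that neighborhood the return map is $C^1$ close to $K$, so its maximal invariant set is a hyperbolic saddle. An orbit with $|\vartheta|\le0.4$ is brought by $K$ and $N$ to the set which $Z$ maps into $\iota_*(\frac12\DD)$. These statements hold for fine pseudo-orbits as well, which proves the lemma.
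\end{proof}

\section{Some lemmas about words and errors}\label{s3}

This section is independent of carousels.
\begin{itemize}
\item Lemma \ref{approx} approximates any move by a word in fifteen letters.
\item Lemmas \ref{frames} and \ref{rigid} show that errors can be averaged to zero, and that every error other than a change of coordinates is detected by a relation between letters.
\item Lemma \ref{correct} and Proposition \ref{slow} use this to build words which correct their own errors.
\end{itemize}

The \emph{letters} are the vector fields
\[
\cA=\{0,\ \pm\partial_1,\ \pm\partial_2,\ \pm x_2\partial_1,\ \pm x_1\partial_2,\ \pm(\log2)x_1\partial_1,\ \pm(\log2)x_2\partial_2,\ \pm x_2^2\partial_2\}.
\]
Let $\varphi_a^t$ be the local flow of $a\in\cA$, and put $\varphi_a=\varphi_a^\tau$. For a word $w=w_0w_1\cdots$, let $\varphi_w$ be the composition of the $\varphi_{w_t}$, with $w_0$ acting first. Let $w|t$ be the prefix of length $t$. If the $t$-th factor is replaced by $\varphi_{w_t}\circ(\id+f_t)$, then to first order $\varphi_w$ becomes $\varphi_w\circ(\id+\cE(w;f))$, where
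\[
\cE(w;f)=\sum_t\varphi_{w|t}^*f_t .
\]

\begin{lemma}\label{approx}
Fix $p$ and a disc. On this disc every gate is within $O(\ell^{-p})$, in each $C^k$ norm, of some $\varphi_w$ with $w$ of length at most $\tau^{-3}\ell^{o(1)}$. The maps $\varphi_{w|t}$ and their inverses are mild. Consequently every move is within $\ell^{-p}$ in $C^p$ of a word of length exactly $\tau^{-4}$.
\end{lemma}

\begin{proof}
Below, ``approximate'' means to an arbitrary fixed power of $\tau$, on domains of radius $\ell^{o(1)}$.

\emph{Step 1.} Let $a$ be a translation, a shear or the quadratic letter. Conjugation by a suitable diagonal letter turns $\varphi_a^t$ into $\varphi_a^{2^\tau t}$. Iterated commutators therefore give exactly the times $\pm\tau(2^\tau-1)^k$, with words of bounded length. By greedy expansion we approximate $\varphi_a^t$ for any real $t$, using $O((1+|t|)/\tau)$ letters.

\emph{Step 2.} Write $(x,y)=(x_2,x_1)$. Brackets of $x^2\partial_x$ with the shears generate $x^2\partial_y$, $xy\partial_x$ and $xy\partial_y$. Moreover
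\[
x^3\partial_x=2[x^2\partial_x,xy\partial_y]-[xy\partial_x,x^2\partial_y].
\]
In a free nilpotent Lie group, the elements of a compact set are bounded products of bounded elements of the generating one-parameter subgroups. Rescale the generators by a small fixed power of $\tau$ and take the nilpotency step large. This approximates the time-$\tau$ map of $\pm x^3\partial_x$ by boundedly many flows from Step 1. Hence we approximate $x\mapsto x/\sqrt{1+x^2}$ and its inverse with $O(\tau^{-2})$ letters.

This map pulls $\partial_x$ back to $\psi(x)\partial_x$, where $\psi(x)=(1+x^2)^{3/2}$. Conjugating by area preserving affine maps, we approximate the flows, for times at most $\tau\ell^{o(1)}$, of the fields
\begin{equation}\label{ridge}
\psi(\xi\cdot x-s)\,v,\qquad |v|=1,\quad \xi\cdot v\ge|\xi|/2,\quad |\xi|^{\pm1},|s|\le\ell^{o(1)},
\end{equation}
where $x$ again denotes a point of the plane.

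\emph{Step 3.} The function $\psi''''(\lambda)=9(1+\lambda^2)^{-5/2}$ has positive Fourier transform. Let $\chi$ be a cutoff equal to $1$ on $[-1,1]$. Integration by parts shows that, for $|\lambda|\le J/2$,
\[
\int\psi(\lambda-s)\cos(s+\alpha)\chi(s/J)\,ds
\]
is a fixed non-zero multiple of $\cos(\lambda+\alpha)$, up to $O(J^{-\infty})$. Replacing the integral by a Riemann sum of mesh $1/J$ also costs $O(J^{-\infty})$.

Now take a mild field $f$ on a disc, extend it periodically, and truncate its Fourier series at frequency $\sqrt J$. For $J$ any fixed positive power of $\ell$, all these errors are $O(\ell^{-\infty})$. By a diagonal choice the same holds for some $J=\ell^{o(1)}$. So $f$ is approximated by a constant field plus a combination of $\ell^{o(1)}$ fields \eqref{ridge}, with coefficients at most $\ell^{o(1)}$. The product of the corresponding flows equals $\id+\tau^kf$ up to a factor $\id+\tau^{k+1}f'$, with $f'$ mild on a slightly smaller disc. Repeating this finitely often approximates $\id+\tau f$.

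A gate is a product of $1/\tau$ such maps, with bounded partial products. For a move, increase $p$, concatenate, and pad with the letter $0$.
\end{proof}

A \emph{frame} is a germ at $0$ of an orientation preserving diffeomorphism. We denote by $J^k$ the space of $k$-jets at $0$ of vector fields.

\begin{lemma}\label{frames}
Let $O$ be an open disc.
\begin{enumerate}
\item Let $V$ be a finite-dimensional space of smooth fields on $O$. The operators $v\mapsto j^k(u^*v)$, for frames with $u(0)\in O$, generate $\operatorname{Hom}(V,J^k)$ as a convex cone.
\item If $0\notin O$, there are frames $d_0=\id,d_1,\dots,d_{M-1}$, with distinct points $d_i(0)\in O$ for $i\ge1$, such that $\sum_ij^r(d_i^*v)=0$ for all polynomial fields $v$ of degree at most $2r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise there are a basis $v_\alpha$ and functionals $\xi_\alpha$, not all zero, with $\sum_\alpha\xi_\alpha(j^ku^*v_\alpha)\ge0$ for all $u$. Let $i$ be the highest degree on which some $\xi_\alpha$ is non-zero.

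Suppose $i\ge1$. Replace $u$ by $u\circ(\id+P)$, with $P$ homogeneous of degree $i+1$. The sum changes by $-\sum_\alpha\xi_\alpha\bigl(DP\cdot Bv_\alpha(u(0))\bigr)$, where $B=Du(0)^{-1}$. This is linear in $P$, so it vanishes. The matrices $B$ span all matrices and the $v_\alpha$ are independent on $O$. Hence every $\xi_\alpha$ kills every $\partial_jP$, a contradiction.

If $i=0$, then $\sum_\alpha\xi_\alpha(Bv_\alpha(x))\ge0$ whenever $\det B>0$. By continuity this holds for all $B$ of rank one, and again $\xi_\alpha=0$.

(2) Take $V$ to be the polynomial fields of degree at most $2r$. Jets of frames form a connected manifold, and by (1) their operators lie in no affine hyperplane. So the map which adds the operators of sufficiently many frames has a regular point. The additive semigroup generated by the operators then contains arbitrarily large balls. By (1) it comes within a bounded distance of every point. Hence it is the whole space.

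Choose disjoint discs $O_1,O_2\subset O$ and a regular tuple with distinct base points in $O_1$. Complete this tuple and $d_0$ to a zero sum, using frames based in $O_2$. Perturb the latter so that their base points are distinct, and restore the sum by adjusting the regular tuple.
\end{proof}

A \emph{rational word} $\omega$ is a finite sequence of letters $a_i$ with rational durations $t_i\ge0$, whose composition $\varphi_\omega$ is defined near $0$. It is \emph{closed} if $\varphi_\omega=\id$. Given polynomial fields $e=(e_a)_{a\in\cA}$, put
\[
I(\omega,e)=\sum_i\int_0^{t_i}\bigl(\varphi_{a_i}^s\circ\varphi_{a_{i-1}}^{t_{i-1}}\circ\dots\circ\varphi_{a_1}^{t_1}\bigr)^*e_{a_i}\,ds .
\]
This is the first order error when each $a$ is replaced by $a+e_a$. If $e_a=[a,\gamma]$ for all $a$, then $I(\omega,e)=\varphi_\omega^*\gamma-\gamma$.

\begin{lemma}\label{rigid}
If $I(\omega,e)=0$ for all closed rational words, then $e_a=[a,\gamma]$ for a polynomial field $\gamma$.
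\end{lemma}

\begin{proof}
Clearly $e_0=0$ and $e_{-a}=-e_a$. A relation valid for all small rational durations may be differentiated. Since translations commute, $\partial_1e_{\partial_2}=\partial_2e_{\partial_1}$. After subtracting some $[a,\gamma]$, the translations therefore have no error.

It follows that a linear word with rational matrix has a constant error, since it normalizes the rational translations. By adding a constant to $\gamma$ we remove the error of $x\mapsto2x$. Conjugation by this map shows that each $e_a$ is homogeneous of the same degree as $a$.

For a linear letter $Ax$ we get $e_a=Bx$. Its error at time one is both linear and constant, so $\int_0^1e^{-sA}Be^{sA}ds=0$. As $A$ has real eigenvalues, $B=0$.

The quadratic letter commutes with translation and doubling of $x_1$, so its error is $\alpha x_2^2\partial_2$. Let $U$ and $V$ be the flows of $\partial_2$ and $-x_2^2\partial_2$, viewed as upper and lower unipotent matrices. For small positive rationals $s,t,u$ and $q=s+u+stu$, we have
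\[
U(s)V(t)U(u)=V(tu/q)\,U(q)\,V(st/q).
\]
Rescaling the time of $V$ changes the upper right entry on the left to first order, and not on the right. Hence $\alpha=0$.
\end{proof}

In the next two statements, estimates hold with all derivatives on discs of radius $\ell^{o(1)}$.

\begin{lemma}\label{correct}
There are words $\sigma(a)$, $a\in\cA$, of a common length $L_0\le\tau^{-3}$, with $\varphi_{\sigma(a)}=\Lambda\varphi_a\Lambda^{-1}$ and the following properties. Their prefixes form a bounded family of diffeomorphisms on a fixed neighborhood of $0$. Suppose that every occurrence of a letter $a'$ has the same error $f^{a'}$, a polynomial of degree less than $r$. Then
\[
\Lambda^*\cE(\sigma(a);f)=\varphi_a^*\Gamma f-\Gamma f+O(\tau^{r/2}|f|).
\]
Here $\Gamma$ is linear, is independent of $a$, has norm $O(\tau^{-2})$, and takes values in polynomial fields of degree at most $2r$.
\end{lemma}

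\begin{proof}
Invert the series $\tau^{-1}\int_0^\tau(\varphi_a^s)^*ds=1+\frac\tau2\operatorname{ad}a+\cdots$ to order $r$. This gives $f^a=\int_0^\tau(\varphi_a^s)^*e_a\,ds+O(\tau^r|f|)$, with $\deg e_a<2r$ and $|e|=O(|f|/\tau)$.

Split the space of such $e$ into the families $([a,\gamma])_a$ and a complement $E$. The first component produces the term with $\Gamma f=\Lambda^*\gamma$. It remains to treat $e\in E$. Put $\mathcal H=\operatorname{Hom}(E,J^r)$ and $[\omega]=j^rI(\omega,\cdot)\in\mathcal H$. This is additive on closed words.

For a closed word $\omega$, let $\omega^u$ consist of $u$, then $\omega$, then the formal inverse of $u$. We have
\begin{equation}\label{conj}
I(\omega^u,e)-I(\emptyset^u,e)=\varphi_u^*I(\omega,e).
\end{equation}
By Lemma \ref{rigid}, the maps $I(\omega,\cdot)$ have no common kernel in $E$. By Lemma \ref{approx}, jets of rational words are dense among jets of frames. So, by Lemma \ref{frames}(1), the maps $j^k\varphi_u^*I(\omega,\cdot)$ generate $\operatorname{Hom}(E,J^k)$ as a cone, for every $k$. Here we use that a dense convex cone is the whole space. There are two consequences.

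First, apply \eqref{conj} to high powers of $\omega$. We find finitely many closed rational words whose classes generate $\mathcal H$ as a cone.

Second, for each $1\le k\le r$, finitely many maps $j^r\partial_1^k\varphi_u^*I(\omega,\cdot)$ form a basis of $\mathcal H$. Let $u_i$ be $u$ preceded by the translation $(i\tau,0)$. Then
\begin{equation}\label{diff}
\sum_{i=0}^k(-1)^{k-i}\binom ki\bigl([\omega^{u_i}]-[\emptyset^{u_i}]\bigr)=\tau^k\bigl(j^r\partial_1^k\varphi_u^*I(\omega,\cdot)+O(\tau)\bigr),
\end{equation}
and the same combination of the lengths of these words is zero. Using $k=1,\dots,r$ in turn, we write any bounded element of $\mathcal H$, up to $O(\tau^r)$, as a combination of the expressions \eqref{diff} with integer coefficients $O(1/\tau)$.

Concatenate $B/\tau$ copies of each word occurring in \eqref{diff}, where $B$ is a large integer. By the first consequence, we can add $O(1/\tau)$ closed words so that the total class is bounded independently of $B$. Call the result $\omega_0$.

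The map $\Lambda\varphi_a\Lambda^{-1}$ is a word $\omega_a$ of duration one, after padding. Indeed, it is $\varphi_a$ for a linear letter, $\varphi_a^1$ for the quadratic letter, and the commutator of a shear and a translation for a translation. Now change the multiplicities in $\omega_0$, according to \eqref{diff}, so that its class becomes $-[\omega_a]+O(\tau^r)$. They stay positive if $B$ is large, and the length does not change. Let $\sigma(a)$ be this word followed by $\omega_a$.

Its length is $O(\tau^{-2})$. Its prefixes are bounded, because completed closed words cancel. Near $0$ its error is $O(|e|/\tau)$, with $r$-jet $O(\tau^r|e|)$. Pulling back by $\Lambda$ gives the estimate.
\end{proof}

We extend $\sigma$ to words by concatenation, and write $\Delta f(t)=f(t+1)-f(t)$.

\begin{proposition}\label{slow}
Let $W=\sigma^m(w)$, and let $f_t$ be polynomial fields of degree less than $r$ and size $O(1)$.
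\begin{enumerate}
\item $(\Lambda^m)^*\cE(W;f)=\cE(w;f')$ with $f'_t=O(\ell)$.
\item Suppose that $f_t=f^{W_t}(t)$, where $f^a(t)=O(1)$ and $\Delta^mf^a(t)=O(\ell^{-m})$ for all $a\in\cA$ and $t\in\mathbb Z$. Then
\[
(\Lambda^m)^*\cE(W;f)=\gamma+\varphi_w^*\gamma'+\cE(w;f'),\qquad f'_t=O(\ell^{-m/3}),
\]
where $\gamma,\gamma'$ are polynomial fields of degree at most $2r$ and size $O(\ell)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each substitution multiplies the errors by $O(L_0/\tau)$, which gives (1).

For (2), undo one substitution. In the $s$-th block, freeze the errors at time $sL_0$ and apply Lemma \ref{correct}. The block contributes
\[
\varphi_a^*\Gamma f((s+1)L_0)-\Gamma f(sL_0)+f_{(1)}^a(s)+O(\tau^{r/2}).
\]
The term $f^a_{(1)}(s)$ collects the differences $f(sL_0+i)-f(sL_0)$. It comes from a pull-back by $\Lambda$, so we may truncate it below degree $r$ within the stated error. Thus $f^a_{(1)}(s)=\sum_iB^a_i\Delta f(sL_0+i)$, where the operators $B_i^a$ do not depend on $s$ and $\sum_i\|B^a_i\|\le\tau^{-8}$. The terms containing $\Gamma$ telescope to the two ends of the word.

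Repeat this $m$ times. All intermediate errors, end terms and amplification factors are $O(\ell)$, so the remainders add up to $O(\ell^{2}\tau^{r/2})$. The last error $f_{(m)}$ is a combination of values of $\Delta^mf$ with total weight at most $(\tau^{-8}L_0^m)^m\le\tau^{-11m^2}$. Hence it is $O(\tau^{9m^2})=O(\ell^{-m/3})$.
\end{proof}

\section{Construction of the model}\label{s4}

\begin{itemize}
\item Subsection \ref{s41} associates a long word $W$ with a short table $T$, and builds a map which looks up the letters of $W$.
\item Subsections \ref{s42} and \ref{s43} define $G$ and $F$ for an arbitrary table.
\item Subsection \ref{s44} defines $H$ and chooses the table so that $W$ realizes $H$.
\end{itemize}
We use negative integer powers $\rho,\eps,\mu$ of $\ell$ and an integer $d\ge3$. They are chosen in the order $\rho,\eps,d,\mu$, each exponent (and $d$) being large in terms of the earlier choices and independent of $m$. Exponents denoted by $c$ do not depend on these choices.

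\subsection{The table}\label{s41}
Identify $\cA$ with $\{0,\dots,14\}$, and let $T:\{0,\dots,\ell-1\}\to\cA$. Let $S$ be an absolute constant, specified in Subsection \ref{s44}. Put $L=L_0^m\tau^{-4}$ and $b=S\ell L$. Note that $30SL\le\ell$. Put $e(0)=1$, and $e(i)=0$ for $i\neq0$. We define a word $W$ of length $b$ by
\begin{equation}\label{W}
W_{\nu\ell L+iL+j}=T\bigl((30\nu+2T(i)+e(i))L+j\bigr)
\end{equation}
for $0\le\nu<S$, $0\le i<\ell$ and $0\le j<L$.

A \emph{scan} is a composition of $\ell$ moves, of total complexity $\ell^c$, in which the $i$-th move is determined by the pair $(T(i),e(i))$. For example, take $\ell$ moves of one variable supported in equally spaced disjoint intervals, the shape of the $i$-th being determined by $(T(i),e(i))$. Their product is a scan followed by a translation: act on the first interval, shift by one spacing, and repeat. Since the factors commute, the same is true of the inverse.

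\begin{lemma}\label{lookup}
There are a number $\eta_1\asymp\ell^{-6}$ and diffeomorphisms $P_a$, $a\in\cA$, of the $(u,z)$-plane which preserve $u$ and satisfy the following for $|z|\le\ell^{-7}$.
\begin{enumerate}
\item $P_a(u,z)=(u,z+\eta_1)$ if $|bu-t|\le1/10$ for an integer $0\le t<b$ with $W_t=a$.
\item $P_a(u,z)=(u,z)$ if $bu$ is within $1/10$ of any other point of $\frac12\mathbb Z$, or if $u\notin[-1,2]$.
\end{enumerate}
Each of $P_a^{\pm1}$ is a product of three scans and boundedly many moves, of complexity $\ell^c$. On $u<-2$ and on $u>3$, each initial partial product is affine or acts on $z$ alone.
\end{lemma}

\begin{proof}
Put $\eta=\ell^{-6}$. All step functions of $bu$ used here have their transitions in the intervals $(t-0.3,t-0.2)$, $t\in\mathbb Z$. Let $\nu(u)$ be such a function which equals $\nu$ at the indices in \eqref{W}, and is constant to their left and right. Let $Q$ be the composition of the following four maps.
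\begin{itemize}
\item Add $Su-\nu(u)$ to $z$.
\item For each $0\le i<\ell$, put $j=\ell Lz-iL$, and add $\eta\bigl((2T(i)+e(i))L+j\bigr)$ to $z$ when $-0.2\le j\le L-0.3$. Cut this off inside $-0.25<j<L-0.25$.
\item Subtract $Su-\nu(u)$ from $z$.
\item Add to $z$ the step function equal to $30\eta L\nu(u)$ at the indices $0\le t<b$, and to $-\eta$ at the other integers.
\end{itemize}
Suppose that $bu$ is within $1/10$ of $t$ or $t+1/2$, with $0\le t<b$. Then $Q$ sends $z$ to $(1+\eta\ell L)z+\eta(k+bu-t)$, where $k$ is the argument of the outer $T$ in \eqref{W}. Near the other points of $\frac12\mathbb Z$, and for $u\notin[-1,2]$, it sends $z$ to $z-\eta$.

For each $k$ with $T(k)=a$, let $Q_a$ add $\eta/100$ to $z$ on $|z/\eta-k|\le1/5$, with support in $|z/\eta-k|<1/4$. Then $P_a=Q^{-1}Q_aQ$ has the required properties, with $\eta_1=\eta/(100(1+\eta\ell L))$.
\end{proof}

\subsection{The blocks of $G$}\label{s42}
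Let $\kappa$ be a large fixed integer, depending on $d$. The map $G$ will be a carousel with
\[
n=\kappa b,\qquad \iota(x)=(-\rho^2x_2,\ \rho x_1+\kappa\rho^3x_2).
\]
We call $x$ the \emph{content} of the point $R^{t/n}\iota(x)$. The rotation carries the content unchanged from place to place. The map $\Psi_G$ will be a product of \emph{blocks}. They act on the content at places in disjoint subintervals of the segment $\Sigma\cap\{\varrho=0\}$, so an orbit meets them in order. We use $(\theta,\varrho)$ as Cartesian coordinates in this subsection.

For a function $f(\theta)$, define the move $Y_f$ in two steps. First apply a zoom, supported in $\Sigma\cap\{|\theta|<2\}$, which near $\varrho=0$ is $\varrho\mapsto\rho^{-\chi(\theta)}\varrho$. Here $0\le\chi\le1$, and the zoom equals $\varrho/\rho$ for $|\theta|\le1$, $|\varrho|\le50\rho$. Then add $f(\theta)$ to the second coordinate, and call the result $u$. At a place $\theta\in[-1,1]$ near which $f'=\kappa$, the content $x$ is sent to
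\begin{equation}\label{load}
u=x_1+f(\theta),\qquad\text{first coordinate }\ \theta-\rho^2x_2 .
\end{equation}
We will arrange that $|x_1|\le3$ at all places with $|\theta|\le2$.

\smallskip\noindent\emph{Local blocks.} A move of the content plane is applied at one place, by conjugating it with $R^{t/n}\iota$. We factor it as follows. A zoom of complexity $\ell^c$ opens up a fixed disc containing no other place. All further zooms and gates are supported in that disc. We factor $Z$ in the same way.

\smallskip\noindent\emph{Sweep blocks.} Let $f(\theta)=\kappa(\theta-\theta')$, with $\theta'\in(-1,1)$ a fixed rational. Let $\mathsf s(u)=u\chi(bu)$, where the cutoff $\chi$ equals $1$ near $0$ and is supported in $(-0.1,0.1)$. Consider the move $\theta\mapsto\theta\mp\rho^2\mathsf s(u)$ on $|f|\le15$, cut off inside $|f|<19$. The block is its conjugate by $Y_f$.

The value of $f$ increases by $1/b$ from one place to the next. By \eqref{load}, the total effect on the content is $\Pi^{\pm1}$, where
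\[
\Pi(x)=\Bigl(x_1,\ x_2+\sum_{i\in\mathbb Z}\mathsf s(x_1+i/b)\Bigr).
\]

\smallskip\noindent\emph{Table blocks.} Such a block is specified by a letter $a$ and a sign. For $0\le j<2^d$, let $\omega_j$ be $1$ or $-1$ according as the binary digit sum of $j$ is even or odd. The sequence starts with $+,-,-,+,-,+,+,-$. Since $\sum_j\omega_jX^j=\prod_{i<d}(1-X^{2^i})$, we have Prouhet's identities
\begin{equation}\label{prouhet}
\sum_j\omega_jj^k=0\qquad(0\le k<d).
\end{equation}
Take fixed, equally spaced rationals $\theta_0<\theta_1<\cdots<\theta_{2^d-1}$ in a subinterval of $(-1,1)$. Choose a fixed smooth function $f_0$ with $|f_0|\le21$ such that:
\begin{itemize}
\item $f_0=20$ outside the subinterval;
\item $f_0'=\pm\kappa$ wherever $|f_0|\le19$, and the zeros of $f_0$ are rational;
\item $f_0'=\kappa$ near each $\theta_j$, with $f_0(\theta_j)=0$ if $\omega_j=-1$ and $f_0(\theta_j)=20$ if $\omega_j=1$.
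\end{itemize}
All these rationals are places. Put $f=f_0-20\sum_j\omega_j\chi(n(\theta-\theta_j))$. At the places, $f$ differs from $f_0$ only at the $\theta_j$, where the values $0$ and $20$ are exchanged.

Let $Y$ be $Y_f$ followed by the contraction $z=\rho\theta$. Let $X$ be a move of the variable $z$ which subtracts $100\rho^3\eps$ near $\eta_1+\rho\theta_0$, and adds the same amount near $\eta_1+\rho\theta_6$. Its support corresponds to small fixed neighborhoods of $\theta_0$ and $\theta_6$ on which $f_0>19$. The block consists of the map
\begin{equation}\label{pass}
Y^{-1}P_a^{-1}XP_aY
\end{equation}
together with a local block $B_*^{\pm1}$, at a place between $\theta_1$ and $\theta_2$ where $|f_0|>19$. Here $B_*$ is a move supported in $\{|x_1|<2,\ |x_2-100\eps|<50\eps\}$. It preserves $x_1$, and adds $10\eps$ to $x_2$ when $|x_1|\le3/2$ and $|x_2-100\eps|\le35\eps$.

Let $g_a^\pm$ be the total effect of the block on the content. Suppose that $bx_1$ is within $1/11$ of $\frac12\mathbb Z$. By Lemma \ref{lookup}, the map \eqref{pass} acts only at the places $\theta_0$ and $\theta_6$, and only if $bx_1$ is near an integer $t$ with $W_t=a$. In that case it adds $100\eps$ to $x_2$ at $\theta_0$ and removes it at $\theta_6$. Hence, for $|x_2|\le20\eps$,
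\begin{equation}\label{g}
g_a^\pm(x)=\begin{cases}x\pm(0,10\eps)&\text{if $bx_1$ is near $t$ and $W_t=a$,}\\ x&\text{otherwise.}\end{cases}
\end{equation}

For other values of $x_1$ we need only a rough estimate. The map \eqref{pass}, and its accumulated effect on the content, are $O(\eps\rho^{-c})$-close to the identity in $C^1$. At places outside the subinterval we have $u>3$, so \eqref{pass} does not affect the content there.

\subsection{The maps $F$ and $G$}\label{s43}
Put $\lambda_a=\Lambda\varphi_a\Lambda^{-1}$ and $\pi(y)=(y_1,y_2+y_1)$. We can write
\[
\lambda_a=\pi^{-1}\beta_a'\pi\beta_a,
\]
where $\beta_a,\beta_a'$ commute with horizontal translations. If $a$ is not linear, take $\beta_a=\lambda_a$ and $\beta'_a=\id$. If $a$ is linear, use the inverse function theorem: the matrices killing $(1,0)$ and those killing $\pi^{-1}(1,0)$ span $\mathfrak{gl}_2$.

Let $B_a$ be a move with displacement $O(\eps)$, supported in $\{|x_1|<2,\ |x_2-10\eps|<3\eps\}$. We require it to act as $\beta_a$ in the coordinate $y=(x-(0,10\eps))/\eps$ when $|x_1|\le3/2$ and $|y_2|\le1/2$. Define $B_a'$ in the same way from $\beta_a'$. These maps and $B_*$ are gates in the coordinates $(x_1,x_2/\eps)$.

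Let $V$ be a move of the variable $x_1$ which is the identity on $[-2,2]$, and sends the rest of $3\DD$ within $1/(20b)$ of the lines $x_1=\pm2$. To obtain it, zoom in at $\pm2$, and zoom out with a cutoff which is wider on the outer side. Put
\[
\Psi_F=V^{-1}\,\Pi^{-1}\Bigl(\prod_ag_a^-B_a'g_a^+B_a'^{-1}\Bigr)\Pi\Bigl(\prod_ag_a^-B_ag_a^+B_a^{-1}\Bigr)V .
\]
Let $F$ be the carousel with data $(b,\ \eps\Lambda^{m+1},\ \Psi_F)$. Let $\Psi_G$ consist of one block for each factor of $\Psi_F$, in order, followed by a local block for the remaining factor $ZKNR^{1/b}$ of $F$. The block $V$ is placed in $\theta<-2$, the last two blocks in $\theta>2$, and all others in $|\theta|<1$. By construction, the return map of $G$ in the chart $\iota_*$ is exactly $F$.

The places of $F$ with $0\le t<b$ are called \emph{active}, and the others \emph{idle}. By \eqref{g}, at an active place
\begin{equation}\label{letters}
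F\bigl(R^{t/b}(\eps y)\bigr)=R^{(t+1)/b}\bigl(\eps\lambda_{W_t}(y)\bigr)\qquad(|y|\le1/5).
\end{equation}
The map $V$ sends every idle place near a line $x_1\in\mathbb Z/b$. Hence $\Psi_F$ is the identity within distance $\eps$ of the idle places.

We check the conditions in the definition of a carousel. In $\Psi_G$, the local blocks are supported within $O(\rho)$ of places. The sweep blocks and the maps \eqref{pass} are $C^1$ close to the identity, within $O(\rho)$ and $O(\eps\rho^{-c})$ respectively. Each product $g_a^-B_ag_a^+B_a^{-1}$ is $O(\eps\rho^{-c})$-close to the identity in $C^0$, and also in $C^1$ away from the supports of $B_*$ and $B_a$. Near the lines $bx_1\in\mathbb Z+\frac12$ it equals $B_*^{-1}B_aB_*B_a^{-1}=\id$. The same holds with $B_a'$. Finally $V$ and $\Pi$ have complexity $\ell^c$. So the conditions hold if $\rho$, and then $\eps$, is small enough.

\subsection{The map $H$ and the choice of the table}\label{s44}
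Take frames $d_i$ from Lemma \ref{frames}(2), with $O$ far above $3\DD$. Choose a fixed embedding $H_0$ of a large round disc $\DD'$ into $\operatorname{int}\frac12\DD'$, and disjoint discs $D_0=3\DD$ and $D_i\ni d_i(0)$, with indices modulo $M$, such that:
\begin{itemize}
\item $H_0(D_i)\subset\operatorname{int}D_{i+1}$, $H_0(D_{M-1})\subset\DD$, and $H_0d_i=d_{i+1}$ near $0$;
\item outside the $D_i$, the chain classes are a hyperbolic fixed sink and a hyperbolic saddle orbit.
\end{itemize}
To get $H_0$, compose the rotation by $2\pi/M$ with a symmetric gradient diffeomorphism having one central sink, $M$ saddles and $M$ outer sinks. Conjugate it to put trapping discs of the outer sinks in position, and then modify it inside these discs.

Cut off $N$ and $R^{1/n}$ inside $D_0$. This extends $G$ from $2\DD$ to a map $\widehat G$ of the plane. Outside $D_0$ it is $C^1$ close to the identity, and near $d_i(0)$, $i\neq0$, it is the identity. It has complexity $\ell^C$, with $C$ independent of $\mu$.

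Let $J_+$ be a zoom supported in $2\DD$ and equal to $x/\mu$ on $\mu\DD$. Let $J_-$ be a zoom supported in $D_0$ and equal to $\mu x$ on $\DD$. Let $J$ be a zoom supported in $\DD'$ and equal to $x/\mu$ on $\frac\mu2\DD'$. Define
\[
H=\mu\cdot(H_0J_-\widehat GJ_+J)\quad\text{on }\DD .
\]
On $\frac\mu2\DD'\supset H(\DD)$, this is a rescaled copy of $H_0J_-\widehat GJ_+$. So $\mu d_1(\mu\DD)$ is a renormalization disc of period $M$, and the return map there is $G$. The disc and the two outside classes persist under $C^1$ perturbations of size $\ell^{-C}$.

There are $60$ table blocks, each with six scans. Thus $H$ is a product of an absolute number $S$ of scans and moves. A move may be regarded as a scan which does nothing when $e(i)=0$. Hence
\[
H=\prod_{\nu<S}\ \prod_{i<\ell}\psi_{\nu,T(i),e(i)},
\]
where the factors act in lexicographic order and \emph{the $30S$ moves $\psi_{\nu,a,e}$ do not depend on $T$}.

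Approximate $\psi_{\nu,a,e}$ by a word $w_{\nu,a,e}$ of length $\tau^{-4}$, using Lemma \ref{approx}. Define $T$ by writing the word $\sigma^m(w_{\nu,a,e})$, which has length $L$, starting at position $(30\nu+2a+e)L$. Fill the remaining positions arbitrarily. Then \eqref{W} says that
\[
W=\sigma^m(w),\quad\text{where $w$ is the concatenation of the }w_{\nu,T(i),e(i)} .
\]
Since $H$ has polynomial complexity, $\varphi_w$ approximates $H$ to any prescribed power of $\ell$. By \eqref{letters}, the return map of $F$ in its chart $\iota_*$ is $\varphi_w$. Put
\[
h(x)=\iota_*^F\bigl(\mu\,d_1(\mu\,\iota_*^G(x))\bigr),
\]
and let $n_0\le\ell^C$ be the product of the three periods. Applying Lemma \ref{carousel} to $F$ and $G$ gives the following.

\begin{proposition}\label{model}
For any prescribed $p$ we can arrange that $\|h^{-1}F^{n_0}h-F\|_{C^p}\le\ell^{-p}$ on a neighborhood of $\DD$. Every embedding $\ell^{-C}$-close to $F$ in $C^1$ has $h(\DD)$ as a renormalization disc of period $n_0$. The number and the periods of the outside classes do not depend on the embedding, and one of these classes is a sink.
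\end{proposition}

None of our exponents depends on $p$. We take $p$ so large that $\varphi_w$ may be replaced by $H$, and each completed subword by its gate, in all estimates below.

\section{Proof of Theorem \ref{A}}\label{s5}

\begin{itemize}
\item In Subsection \ref{s51} we describe how the orbit of $h(\DD)$ depends on the initial point.
\item In Subsection \ref{s52} we estimate the linearized renormalization.
\item In Subsection \ref{s53} we pass to nonlinear perturbations and conclude.
\end{itemize}

At each place of $F$ we take the ball $|y|\le1/10$ in a chart. The chart is $R^{t/b}(\eps y)$ at an active place, and $R^{t/b}(\ell\mu\tau^{m+1}\eps y)$ at an idle place. The orbit of a neighborhood of $h(\DD)$ stays in the parts $|y|\le\tau^{1/2}$ of these balls.

We write a perturbation of $F$ on the balls as $F\circ(\id+v_t)$, in these charts. Let $\|v\|$ be the largest of the $C^r$ norms of the $v_t$. The \emph{slow norm} $\|v\|_{\rm sl}$ is the infimum of the numbers $A$ for which $\|v_t\|_{C^r}\le A$ at the idle places, and at the active places
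\[
v_t(y)=V^{W_t}(t/b,y),\qquad\|\partial_s^kV^a(s,\cdot)\|_{C^r}\le A\quad(a\in\cA,\ s\in\mathbb R,\ 0\le k\le m).
\]
To first order, the return map in the chart $h$ is $F\circ(\id+\cL v)$, where
\[
\cL v=\sum_{i<n_0}(F^ih)^*v .
\]
We measure $\cL v$ on the same family of balls. Quantities of relative size $O(\ell^{C-m/3})$ are called \emph{negligible}. Exponents denoted by $C'$ may depend on $m$, but not on $p$.

\subsection{Dependence on the initial point}\label{s51}
Take the point $x$ with coordinate $y$ in the ball at the place $t$. A \emph{state} $k(y)$ is the image of $\mu d_1(\mu\iota_*^G(x))$ under a prefix of $www\cdots$, up to the first return. Each state belongs to one step of $G$, hence to a place $\theta$ of $G$.

A state is \emph{regular} in a list of variables including $y$ if its derivatives up to order $2r$ in these variables are at most $\ell^{o(1)}$, and those of $(D_yk)^{-1}$ are $O(\ell^C)$. The pull-back of a field by a regular state thus loses a factor $\ell^C$, with $C$ independent of $r$.

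A \emph{passage} is a component of $\{|f|<15\}$ for a sweep block, or of $\{|f_0|<15\}$ for a table block. Its places are $\theta=\theta'\pm i/(\kappa b)$, where $\theta'$ is the zero of this function and $i/b$ is its value. The following states are called \emph{exposed}:
\begin{itemize}
\item all states at places in the passage of a sweep block;
\item the states inside the factor $P_a^{-1}XP_a$ of a table block, at the places in its passages and at its places $\theta_j$.
\end{itemize}

\begin{assertion}\label{regular}
All states are regular in $y$. For an active place $t$, put $s=t/b$.
\begin{enumerate}
\item A state which is not exposed, or at whose place the relevant block has $|f|>10$, depends on $t$ only through $W_t$ and $s$. It extends regularly in $(s,y)$ to real $s$ near $[0,1]$. The same holds inside $X$ at a place where $f=0$.
\item An exposed state at the $i$-th place of a passage, other than a $\theta_j$, depends on $t$ and $i$ only through $W_t$, the integer $t+i$, and $(\theta,s)$. It extends regularly in $(\theta,s,y)$.
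\end{enumerate}
\end{assertion}

\begin{proof}
The effect of the completed steps of $H$ and $G$ was computed in Section \ref{s4}. For an active place, the content has the form $(s,0)+\eps\phi(y)$, where $\phi$ lies in a bounded family of diffeomorphisms. The map $\phi$ is determined by $W_t$ and by the place of $G$. The only exception is inside a sweep block, where it is determined by $W_t$ and the sign of $t+i$. It is constant along a passage of a table block.

The current, incomplete step is a composition of boundedly many maps of three kinds:
\begin{itemize}
\item linear maps of polynomial norm and conorm, after which the derivatives of the state are still bounded;
\item gates, and prefixes of the words approximating them, which are mild with their inverses;
\item maps of complexity $A$, applied to variables whose derivatives are $O(A^{-C})$.
\end{itemize}
Each kind preserves regularity. We go through the factors.

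The maps $J,J_\pm$ and the multiplication by $\mu$ are of the first kind along our orbits, and $H_0$ is a gate. In $D_i$, $i\ne0$, the plane of $G$ is scaled by $\mu$, so $\widehat G$ is of the third kind if $\mu$ is small. An idle ball has radius less than $\mu$. For such a ball, therefore, the earlier steps of $G$ and the factors of $\widehat G$ are of the third kind also in $D_0$. It remains to follow an active ball through $\widehat G$ in $D_0$.

The maps $R^{1/n}$ and $N$ are gates. The move $K$, and a local block or $Z$ at a different place, act by zooms of complexity $\ell^c$ on a set of size $O(\rho)$, or not at all. At its own place a local block, or $Z$, magnifies the content linearly. Near the active places of $F$, the moves applied there consist of gates and of linear magnifications of $x_2$ by at most $1/\eps$.

The zoom in $Y_f$ multiplies a variable of size $O(\rho)$ by at most $\rho^{-\chi(\theta)}$, and its logarithmic derivatives are $O(\log\ell)$. The narrow bumps in $f$ need zooms of complexity $\ell^c$ in the first coordinate, which varies by $O(\rho^2)$ at a given place.

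In $P_a^{\pm1}$, the derivatives of $z$ in $(\theta,s,y)$ are $O(\rho)$. If $|f|>10$, the last sentence of Lemma \ref{lookup} applies. At places with $|\theta|\ge2$ or off $\Sigma$, the variable $u$ also varies by only $O(\rho)$. In a passage we have $u=(t+i)/b+O(\eps)$, where the last term depends only on $\phi(y)$. So for fixed $t+i$ the map is of the third kind. The zoom in $u$ of a sweep block is treated in the same way; it is the identity for $|u|\ge1$.

To factor $X$, we first isolate a neighborhood of $z=\eta_1$ by a zoom of complexity $\ell^c$. There we magnify $z-\eta_1$ linearly to the scale of $\theta$, and apply a gate. The state entering $X$ is $(u,z)$ or $(u,z+\eta_1)$, according to $W_{t+i}$. If $f=0$, this letter is $W_t$.

Finally, the zooms attached to local blocks, to $K$ and $Z$, and to the narrow bumps are supported away from the passages of the sweep blocks. So there all factors are regular in $\theta$ too. In a passage of a table block, the completed map $Y$ is affine at the places other than the $\theta_j$. This gives the dependence on $\theta$ in (2).
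\end{proof}

\subsection{The linearized renormalization}\label{s52}
Between two consecutive states, the orbit of $F$ runs through nested prefixes of the words $\sigma(a)$. These are bounded maps conjugated by powers of $\Lambda$. At the idle places, the whole state is scaled by $1/\ell$ relative to its size. So, by Assertion \ref{regular}, the maps $F^ih$ from ball to ball satisfy
\begin{equation}\label{thin}
\|F^ih\|_{C^{2r}}\le\tau^{1/2},\qquad\|(D(F^ih))^{-1}\|_{C^{r}}\le\ell^C .
\end{equation}
Replacing each $v_t$ by its Taylor polynomial of degree $r-1$ therefore changes $\cL v$ by $O(\ell^C\tau^{r/2}\|v\|)$, which is negligible. We make this replacement in the next two proofs. The error of one step of $H$ along the active places is then $(\Lambda^m)^*\cE(W;\Lambda^*v)$.

\begin{proposition}[Slow errors are changes of coordinates]\label{P1}
For every $v$ there is a smooth field $\xi$ near $\DD$, of $C^{2r}$ norm at most $\ell^{C'}\|v\|_{\rm sl}$, such that
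\[
\|\cL v-(F^*\xi-\xi)\|\le\ell^{C-m/3}\|v\|_{\rm sl}.
\]
\end{proposition}

\begin{proof}
Since $b\ge\ell$, Proposition \ref{slow}(2) applies. The errors at the idle places are polynomial fields acting before or after $w$. Hence the error of one step of $H$ is $\gamma+H^*\gamma'+\cE(w;f')$. Here $\gamma,\gamma'$ have degree at most $2r$, and size $O(\ell^C\|v\|_{\rm sl})$ in the coordinate $x/\mu$. The $f_t'$ are negligible, and so is their contribution, by Assertion \ref{regular}.

Write the other terms as $(H^*\gamma'-\gamma')+(\gamma+\gamma')$. The first telescopes along the orbit to $F^*\xi-\xi$, where $\xi$ is the pull-back of $\gamma'$ by the initial state. During one step of $G$, the second is pulled back once by each of the maps $x\mapsto\mu d_i(\mu x)$, at the same point $x$. By Lemma \ref{frames}(2), the sum is $O(\ell^C\mu^r\|v\|_{\rm sl})$ with all derivatives. Its contribution is negligible.
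\end{proof}

\begin{proposition}[All errors become slow]\label{P2}
If $v$ vanishes at the idle places, then $\cL v=v'+v''$ with
\[
\|v'\|_{\rm sl}\le\ell^{C}\|v\|,\qquad\|v''\|\le(\ell^{-1}+\ell^{C-m/3})\|v\| .
\]
\end{proposition}

\begin{proof}
Let $\|v\|=1$. By Proposition \ref{slow}(1), each letter of $w$ carries a smooth error of size $O(\ell^2)$. \emph{This error is the same at every step of $H$.} The field $\cL v$ is the sum of the pull-backs of these errors by all states, and there are at most $\ell^C$ states. On the idle balls, regularity in $y$ is all we need. On the active balls, the states of Assertion \ref{regular}(1) contribute a term of slow norm $O(\ell^C)$.

\emph{Passages.} Let $\chi$ be a cutoff equal to $1$ on $[-11,11]$ and supported in $(-15,15)$. Split the contribution of the exposed states at the $i$-th place with the weights $\chi(i/b)$ and $1-\chi(i/b)$. The second part is covered by Assertion \ref{regular}(1).

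Suppose first that the passage contains no $\theta_j$. By Assertion \ref{regular}(2), the first part has the form
\[
\sum_i\chi(i/b)\,E^{W_t}_{t+i}\Bigl(\theta'\pm\frac i{\kappa b},s,y\Bigr)
=\sum_k\chi\Bigl(\frac kb-s\Bigr)E^{W_t}_k\Bigl(\theta'\pm\frac{k/b-s}\kappa,s,y\Bigr),
\]
where the functions $E_k^a$ have derivatives $O(\ell^C)$. For each letter $W_t$, the right side is a smooth function of $(s,y)$ with derivatives $O(\ell^C)$. So its slow norm is $O(\ell^C)$.

If the passage contains some $\theta_j$, then $\omega_j=-1$ and $\theta_j$ is the place $i=0$. There $f=20$, so the true contribution of this place is slow. However, the term $i=0$ is missing from the sum above. We add that term and subtract it.

\emph{The remaining terms.} For each table block we are left with a sum over $j$. Its $j$-th term is $\omega_j$ times the error of $P_a^{-1}XP_a$ at the place $\theta_j$, computed with $f(\theta_j)=0$ and $f'=\kappa$. The errors inside $X$ are slow by Assertion \ref{regular}(1).

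Transport the errors of $P_a$ to its input, and those of $P_a^{-1}$ to its output. This gives two fields $E^-(u,z)$ and $E^+(u,z)$, independent of $j$, whose $k$-th derivatives are $O(\ell^{c(k+1)})$.

Let $x$ be the content on entering the block. Just before and just after the place $\theta_j$, the content is $x+(0,\eps q_j^-)$ and $x+(0,\eps q_j^+)$. If $W_t\ne a$, all $q_j^\pm$ vanish. If $W_t=a$, then
\[
q_j^-=100\cdot\mathbf 1_{1\le j\le6}+q\,\mathbf 1_{j\ge2},\qquad
q_j^+=100\cdot\mathbf 1_{0\le j\le5}+q\,\mathbf 1_{j\ge2},
\]
where $q=\pm10$ has the sign of the block. The initial values of $\omega_j$ show that in both cases
\begin{equation}\label{balance}
\sum_j\omega_jq_j^-=\sum_j\omega_jq_j^+=0 .
\end{equation}
By \eqref{load}, the remaining error, in the coordinate $x/\eps$, is
\[
\frac1\eps\sum_{\pm}\sum_j\omega_j\,\bigl(E_u^\pm,\ -\rho^{-3}E_z^\pm\bigr)\bigl(x_1,\ \rho\theta_j-\rho^3x_2-\rho^3\eps q_j^\pm\bigr).
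\]
If we omit the $q_j^\pm$, Taylor's formula in $z$ and \eqref{prouhet} bound this by $O(\eps^{-1}\rho^{-3}\ell^c(\rho\ell^c)^d)$. Restoring them adds
\[
\sum_\pm\Bigl(0,\ \partial_zE_z^\pm(x_1,0)\sum_j\omega_jq_j^\pm\Bigr)+O(\rho\ell^c),
\]
and the sum here vanishes by \eqref{balance}. The same bounds hold for the derivatives in $y$, since each of them brings a factor $\eps\ell^c\le1$. The pull-back from $x/\eps$ to $y$ is bounded. With $\rho$ small, and $d$ large in terms of $\rho$ and $\eps$, the total is at most $\ell^{-1}$.
\end{proof}

\subsection{Infinite renormalization}\label{s53}

\begin{lemma}\label{nonlinear}
Let $\widetilde F$ be a $C^r$ perturbation of $F$ with error $v$, and let $\xi$ be a smooth field near $\DD$. Suppose that $\delta=\|v\|+\|\xi\|_{C^{2r}}\le\ell^{-C'}$. Put $\widetilde h=h\circ(\id+\xi)$. Then $\widetilde h^{-1}\widetilde F^{n_0}\widetilde h$ is within $\ell^{C'}(\delta+\ell^{-p})$ of $F$ in $C^1(\DD)$. Its error $\widehat v$ satisfies
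\[
\|\widehat v-(\cL v+\xi-F^*\xi)\|\le\ell^{C-m/3}\|v\|+\ell^{C'}(\delta^2+\ell^{-p}).
\]
\end{lemma}

\begin{proof}
The unperturbed composition has at most $\ell^C$ factors and complexity $\ell^C$. So the perturbed orbit stays within $\ell^C\delta$ of the unperturbed one. In particular it stays in the balls, and the $C^1$ estimate follows.

Expand the derivatives of order at most $r$ by the chain rule. The derivatives of $v_t$ of order less than $r$ are Lipschitz with constant $O(\|v\|)$. Hence the terms which do not contain $D^rv_t$ differ from their linearization by at most $\ell^{C'}\delta^2$.

A term containing $D^rv_t$ also contains $r$ first derivatives of the preceding composition, each at most $2\tau^{1/2}$ by \eqref{thin}. Its only other factor is the first derivative of the following composition, which is $O(\ell^C)$. These terms are negligible, both in the composition and in its linearization.
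\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $C_1$ be larger than the exponents $C$ in Propositions \ref{P1} and \ref{P2} and Lemma \ref{nonlinear}. It does not depend on $m$. Fix $m>6C_1+9$, and put $r_0=r$. Let $\alpha$ be a negative power of $\ell$ which is small in terms of the exponents $C'$. Then choose $p$ with $\ell^{-p}\le\alpha^2$, and finally take $\ell$ large.

Let $\mathcal V$ be the set of $C^r$ embeddings of $\DD$ which are $\sqrt\alpha$-close to $F$ in $C^1$, and whose error can be written as
\[
v=v'+v'',\qquad\|v'\|_{\rm sl}\le\alpha,\qquad\|v''\|\le\ell^{-C_1-1}\alpha,
\]
with $v''=0$ at the idle places. It contains a $C^r$ neighborhood of $F$.

Given $\widetilde F\in\mathcal V$, let $\xi$ be the field which Proposition \ref{P1} gives for $v'$. By Proposition \ref{P2} and Lemma \ref{nonlinear}, the error of $\widetilde h^{-1}\widetilde F^{n_0}\widetilde h$ is the sum of a term of slow norm at most $\alpha/\ell$ and a term of norm $O(\ell^{-C_1-2}\alpha)$. We transfer the idle part of the second term to the first. The $C^1$ distance from $F$ is at most $\ell^{C'}\alpha<\sqrt\alpha$. Thus the return map is again in $\mathcal V$.

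By Proposition \ref{model} and induction, $\widetilde F$ has nested renormalization discs $\Delta_k$ of periods $n_0^k$. Each level leaves behind the same finite list of hyperbolic periodic classes, including a sink. The orbit of $\widetilde h(\DD)$ lies in the balls, and by \eqref{thin} the maps $\widetilde F^i\widetilde h$ contract from ball to ball by a factor at most $2\tau^{1/2}$. Hence the diameters of all iterates of $\Delta_k$ tend to zero. The intersection of the orbits of the $\Delta_k$ is therefore an odometer, and it is the only other chain class.

For two maps in $\mathcal V$, match the discs $\widetilde F^i(\Delta_k)$ by their indices, and match the periodic points of each level inside corresponding discs. This is a bijective conjugacy between the chain recurrent sets. It is continuous because the periodic points are isolated and the diameters tend to zero.

Now let $M$ be a surface. Take the time-one map of a Morse--Smale gradient flow, and a trapping disc around one of its sinks. Two orientation preserving embeddings of a disc in its interior differ by an isotopy supported in the interior. So we can change the map, by an isotopy inside that disc, into a copy of $F$. A small $C^r$ neighborhood of the result is the required set $\mathcal U$.

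Finally let $\dim M\ge3$. Near a sink of a gradient flow, insert the negative gradient flow of $(|x|^2-1)^2+|y|^2$, where $(x,y)\in\mathbb R^3\times\mathbb R^{\dim M-3}$. It has one hyperbolic fixed point and an attracting $2$-sphere. Take its time-$t$ map, and compose it with a diffeomorphism which is isotopic to the identity, is supported near the sphere, preserves $|x|$ and $y$, and induces our surface example on the sphere. For large $t$ the sphere is $r$-normally hyperbolic. By the persistence theorem of \cite{HPS}, every $C^r$ nearby diffeomorphism has a $C^r$ nearby invariant sphere, which is the maximal invariant set of a fixed trapping neighborhood. The induced map is $C^r$ close to the surface example. The other chain classes are finitely many hyperbolic fixed points. This completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B} P. Berger, Generic family with robustly infinitely many sinks, Invent. Math. 205 (2016).
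\bibitem{BGH} P. Berger, N. Gourmelon and M. Helfter, Every diffeomorphism is a total renormalization of a close to identity map, Invent. Math. 239 (2025).
\bibitem{BD} C. Bonatti and L. J. D\'iaz, Robust heterodimensional cycles and $C^1$-generic dynamics, J. Inst. Math. Jussieu 7 (2008).
\bibitem{BF} R. Bowen and J. Franks, The periodic points of maps of the disk and the interval, Topology 15 (1976).
\bibitem{C} S. Crovisier, Birth of homoclinic intersections: a model for the central dynamics of partially hyperbolic systems, Ann. of Math. 172 (2010).
\bibitem{CLPY} S. Crovisier, M. Lyubich, E. Pujals and J. Yang, Renormalization of unicritical diffeomorphisms of the disk, arXiv:2401.13559.
\bibitem{CP} S. Crovisier and E. Pujals, Essential hyperbolicity and homoclinic bifurcations: a dichotomy phenomenon/mechanism for diffeomorphisms, Invent. Math. 201 (2015).
\bibitem{CPT} S. Crovisier, E. Pujals and C. Tresser, Mildly dissipative diffeomorphisms of the disk with zero entropy, arXiv:2005.14278.
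\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, J. Comput. System Sci. 78 (2012).
\bibitem{G} P. G\'acs, Reliable computation with cellular automata, J. Comput. System Sci. 32 (1986).
\bibitem{GST} J.-M. Gambaudo, S. van Strien and C. Tresser, H\'enon-like maps with strange attractors: there exist $C^\infty$ Kupka--Smale diffeomorphisms on $S^2$ with neither sinks nor sources, Nonlinearity 2 (1989).
\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, Invariant manifolds, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{KV} K. Khodjasteh and L. Viola, Dynamically error-corrected gates for universal quantum computation, Phys. Rev. Lett. 102 (2009).
\bibitem{KNS} S. Kiriki, Y. Nishizawa and T. Soma, Heterodimensional tangencies on cycles leading to strange attractors, Discrete Contin. Dyn. Syst. 27 (2010).
\bibitem{KSS} O. Kozlovski, W. Shen and S. van Strien, Density of hyperbolicity in dimension one, Ann. of Math. 166 (2007).
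\bibitem{LT} D. Li and D. Turaev, Persistence of heterodimensional cycles, Invent. Math. 236 (2024).
\bibitem{N} S. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, Publ. Math. IH\'ES 50 (1979).
\bibitem{P88} J. Palis, On the $C^1$ $\Omega$-stability conjecture, Publ. Math. IH\'ES 66 (1988).
\bibitem{P00} J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, Ast\'erisque 261 (2000).
\bibitem{P05} J. Palis, A global perspective for non-conservative dynamics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005).
\bibitem{PS} E. Pujals and M. Sambarino, Homoclinic tangencies and hyperbolicity for surface diffeomorphisms, Ann. of Math. 151 (2000).
\bibitem{T} D. Turaev, Maps close to identity and universal maps in the Newhouse domain, Comm. Math. Phys. 335 (2015).
\end{thebibliography}

\end{document}
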